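\documentclass[11pt]{article}

\usepackage{amssymb,amsthm,amsmath,times}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{dfn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem*{rmks}{Remarks}

\newcommand{\sfE}{\mathsf{E}}
\newcommand{\sfK}{\mathsf{K}}
\newcommand{\sfM}{\mathsf{M}}
\newcommand{\sfm}{\mathsf{m}}
\newcommand{\sfn}{\mathsf{n}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\bff}{\mathbf{f}}
\renewcommand{\d}{\mathrm{d}}
\newcommand{\s}{\sigma}
\renewcommand{\phi}{\varphi}
\newcommand{\fin}{\nolinebreak\hspace{\stretch{1}}$\lhd$}

\begin{document}

\title{\textbf{A Bergelson--Host--Kra decomposition over every countable group}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Bergelson, Host and Kra showed that a multiple correlation sequence of an ergodic transformation is the sum of a nilsequence and a null sequence. We prove a decomposition of this kind for any number of commuting actions of an arbitrary countable group, amenable or not. The structured part comes from a nilpotent-by-compact compactification of the group. This identifies the limits of the correlations along minimal idempotent ultrafilters and gives characteristic $\s$-algebras for them, which were previously known only for two actions. We also prove that the associated nonconventional averages along random walks converge in norm. The proofs are built on Walsh's reduction, in the form given to it by Austin.
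\end{abstract}

\section{Introduction}

Let $G$ be a countable group, and let $T_1,\ldots,T_k$ be actions of $G$ on a standard probability space $(X,\mu)$ which preserve $\mu$ and commute with one another. Write $T_{(i,j]}^g := T_{i+1}^g\cdots T_j^g$, an empty product being the identity. The \textbf{correlation function} of real-valued $f_0,\ldots,f_k\in L^\infty(\mu)$ is
\begin{equation}\label{eq:corr}
\phi(g) := \int_X f_0\cdot(f_1\circ T_{(0,1]}^g)(f_2\circ T_{(0,2]}^g)\cdots(f_k\circ T_{(0,k]}^g)\,\d\mu.
\end{equation}
If $G$ is Abelian, then $T_{(0,1]},\ldots,T_{(0,k]}$ can be any commuting tuple of actions. For general $G$, this is the form of multiple correlation proposed in~\cite{BMZ}. Our main result describes these functions. Its terms are defined in Section~\ref{sec:background}.

\begin{thm}\label{thm:A}
For every countable group $G$ and every $k\geq 1$, the function~(\ref{eq:corr}) has a unique decomposition
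\[\phi = \psi+\eta\]
in which $\psi$ is a $k$-step nilfunction and $\eta$ is null. Moreover:
\begin{itemize}
\item[i)] $\lim_{g\to p}\phi(g) = \psi(e)$ for every minimal idempotent ultrafilter $p$ on $G$;
\item[ii)] $\psi$ is unchanged if each $f_j$ is replaced by $\sfE(f_j\,|\,\Sigma_j)$, where $\Sigma_j$ is the $\s$-algebra built from $k$ relatively compact extensions in~(\ref{eq:Sigma}) below.
\end{itemize}
\end{thm}

For $k=1$ this is the classical splitting of a matrix coefficient into almost periodic and weakly mixing parts (see~\cite{dLG}). For $G=\mathbb{Z}$ and powers of one transformation, the decomposition is due to Bergelson, Host and Kra~\cite{BHK} in the ergodic case and to Leibman~\cite{Lei} in general. Frantzikinakis~\cite{Fra} treated commuting transformations, with a small error in place of a null one. Exact decompositions were then obtained by Leng~\cite{Leng} and, for polynomial iterates in nilpotent groups, by Andreevski and Hern\'andez~\cite{AH}, whose proof also draws on Walsh's ideas.

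Much less has been known for other groups. If $G$ is amenable, the F\o lner averages associated to~(\ref{eq:corr}) converge~\cite{Zor,AusAmen}, and Robertson~\cite{Rob} has found characteristic $\s$-algebras for them. Without amenability, Bergelson and McCutcheon~\cite{BM} used limits along minimal idempotents in place of averages, and analyzed those limits when $k=2$. Bergelson, Robertson and Zorin-Kranich point out in~\cite[Section 1]{BRZ} that no characteristic $\s$-algebras were known for such limits of longer correlations. Parts (i) and (ii) settle that problem, and show in addition that the limit does not depend on the idempotent.

The proof shows that one can average after all. Call a probability measure $\s$ on $G$ \textbf{generating} if its support generates $G$ as a group, and put $\s_N := \frac1N\sum_{n=1}^N\s^{\ast n}$.

\begin{thm}\label{thm:B}
For every countable group $G$, every generating $\s$ and all $f_1,\ldots,f_k\in L^\infty(\mu)$, the averages
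\[\Lambda_N(f_1,\ldots,f_k) := \sum_{g\in G}\s_N(g)\prod_{i=1}^k f_i\circ T^g_{(0,i]}\]
converge in $\|\cdot\|_2$, and their limit does not depend on $\s$.
\end{thm}

The main tool is the reduction introduced by Walsh~\cite{Wal}. If a function is an average over $g$ of products of translates, then shifting $g$ converts its correlations into correlations of lower order. Zorin-Kranich~\cite{Zor} applied this to~(\ref{eq:corr}) for amenable groups. We use Austin's version~\cite{AusWal}, in which all the shifts are handled at once by a coupling with a canonical process.

In those papers, the F\o lner property is what allows one to shift $g$. Our substitute is Proposition~\ref{prop:forget}, which says that an average over a product $hg$ cannot detect the factor $h$, provided $hg$ is distributed like $g$. We apply it three times: to a random walk, to a mixture of two idempotent ultrafilters, and to a single idempotent. This yields, respectively, an invariant mean, a group, and a tower of compact group extensions.

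\section{Background}\label{sec:background}

\subsection{Measure theory and ergodic theory}

A tuple $(X,\mu,T_1,\ldots,T_k)$ as above is a \textbf{$k$-system}. It is the same thing as an action of $G^k$, which we write as $T^v$ for $v\in G^k$. We allow $k=0$. By choosing a model, we may take $X$ to be compact metric and the action to be continuous. If $Y$ is another compact metric space, $f\in L^1(\mu)$ and $F\in C(Y)$, then $\lambda\mapsto\int f\otimes F\,\d\lambda$ is vaguely continuous on the probability measures on $X\times Y$ with first marginal $\mu$. This follows by approximating $f$ with continuous functions.

Let $S$ be a $\mu$-preserving $G$-action and $\Phi$ an $S$-invariant $\s$-subalgebra. We write $\sfK(S\,|\,\Phi)$ for the $\s$-algebra of the largest relatively compact extension of $\Phi$ for $S$. Two facts from the Furstenberg--Zimmer theory will be used; they hold for all countable groups~\cite[Chapter 3]{KL}.
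\begin{itemize}
\item[(K1)] $\sfK(S\,|\,\Phi)$ is preserved by $S$, and by any automorphism that commutes with $S$ and preserves $\Phi$.
\item[(K2)] If $f\in L^\infty(\mu)$ and $\sfE(f\,|\,\sfK(S\,|\,\Phi))=0$, then $f\otimes f$ is orthogonal to all $(S\times S)$-invariant functions on the relative product $(X^2,\mu\otimes_\Phi\mu)$.
\end{itemize}

Given a $k$-system and $0\le j\le k$, let $S_1,\ldots,S_k$ be the list of actions
\[T_{(j,j+1]},\ T_{(j,j+2]},\ \ldots,\ T_{(j,k]},\ \ T_{(j-1,j]},\ T_{(j-2,j]},\ \ldots,\ T_{(0,j]},\]
and define
\begin{equation}\label{eq:Sigma}
\Phi_0 := \{\emptyset,X\},\qquad \Phi_l := \sfK(S_l\,|\,\Phi_{l-1}),\qquad \Sigma_j := \Phi_k.
\end{equation}
Each $S_l$ is either some $T_i$ that does not occur in $S_1,\ldots,S_{l-1}$, or the product of $S_{l-1}$ with such a $T_i$. So $S_l$ preserves $\Phi_{l-1}$ by (K1), and the recursion makes sense. Towers of this type appear in~\cite{BM,Rob}.

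\subsection{Means and ultrafilters}

A \textbf{mean} is a positive linear functional $\sfm$ on $\ell^\infty(G)$ with $\sfm(1)=1$. We also write $\sfm_g\phi(g)$ for $\sfm(\phi)$. Elements of $G$, probability measures on $G$ and ultrafilters on $G$ are all regarded as means. Every mean is a weak$^\ast$ limit of finitely supported probability measures. Put
\[R_\sfn\phi(h) := \sfn_g\phi(hg),\qquad (\sfm\sfn)(\phi) := \sfm(R_\sfn\phi).\]
This product is associative, and affine in each factor. It is weak$^\ast$ continuous in $\sfm$, and it is also weak$^\ast$ continuous in $\sfn$ when $\sfm$ is a probability measure. We set $\check\phi(g) := \phi(g^{-1})$ and $\check\sfm(\phi) := \sfm(\check\phi)$.

The ultrafilters form a compact subsemigroup $\beta G$. It has minimal left ideals, and each such ideal $L$ has the following standard properties~\cite{HS}.
\begin{itemize}
\item[(L1)] $L$ is compact, and the left action of $G$ on $L$ is minimal.
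\item[(L2)] If $q\in L$ is idempotent, then $rq=r$ for all $r\in L$, and $qL$ is a group with identity $q$.
\item[(L3)] Every $r\in L$ satisfies $qr=r$ for some idempotent $q\in L$.
\end{itemize}
An idempotent is \textbf{minimal} if it lies in a minimal left ideal.

\subsection{Nilfunctions and null functions}

\begin{dfn}\label{dfn:nil}
A \textbf{$k$-step nil-compactification} of $G$ consists of a group $Z$ with a compact Hausdorff topology for which right translations are continuous, a homomorphism $\theta:G\to Z$ with dense image, and normal subgroups $Z=K_0\geq K_1\geq\cdots\geq K_k=\{e\}$, such that for $1\le j\le k$:
\begin{itemize}
\item $Z/K_j$ is Hausdorff, and $K_{j-1}/K_j$ is a compact topological group whose action on $Z/K_j$ by left multiplication is jointly continuous;
\item $[K_1,K_{j-1}]\le K_j$, and if $G$ is Abelian then $[Z,K_{j-1}]\le K_j$.
\end{itemize}
A \textbf{$k$-step nilfunction} is a function $F\circ\theta$ with $F\in C(Z)$.
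\end{dfn}

Thus $Z/K_1$ is a compact topological group and $K_1$ is nilpotent of class at most $k-1$. The flow $z\mapsto z\theta(g)$ is a tower of $k$ compact group extensions, so it is distal. When $G=\mathbb{Z}$, a theorem of Qiu and Zhao~\cite{QZ} shows that this flow is an inverse limit of $k$-step nilsystems, so nilfunctions are then nilsequences in the usual sense. We will not need that fact.

A bounded function $\eta$ on $G$ is \textbf{null} if, for every generating $\s$,
\[\sup_{a\in G}\sum_g\s_N(g)\big(|\eta(ag)|+|\eta(ga)|\big)\longrightarrow 0\quad\hbox{as }N\longrightarrow\infty.\]
When $G$ is amenable, our proof will also show that the function $|\eta|$ in Theorem~\ref{thm:A} has mean zero along every F\o lner sequence.

\section{Averaging without amenability}

\subsection{Canonical processes and reduction}

Let $\C_k$ be the set of all functions~(\ref{eq:corr}), over all $k$-systems and all $f_0,\ldots,f_k$ bounded by $1$. Let $\A_k$ be its linear span. The elements of $\C_0$ are constants, and $\C_{k-1}\subseteq\C_k$.

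Let $Y_k := ([-1,1]^{k+1})^{G^k}$, with the $G^k$-action $(S^wy)_v := y_{vw}$, and let $\xi_0,\ldots,\xi_k\in C(Y_k)$ be the components of the coordinate $y_e$. A \textbf{canonical process} is an invariant probability measure on $Y_k$.

\begin{lem}\label{lem:closure}
The set $\C_k$ is convex, and is closed under pointwise limits, products, left and right translations, and $\phi\mapsto\check\phi$.
\end{lem}

\begin{proof}
The map $x\mapsto(f_0(T^vx),\ldots,f_k(T^vx))_v$ is equivariant. Hence $\C_k$ is the set of correlation functions of $\xi_0,\ldots,\xi_k$ under all canonical processes. It is therefore a continuous affine image of a compact convex set. Products are realized on product systems.

The function $g\mapsto\phi(ag)$ is the correlation function of the functions $f_i\circ T^a_{(0,i]}$. Composing the integrand with $T_{(0,k]}^{a^{-1}}$ shows that $g\mapsto\phi(ga)$ is that of the functions $f_i\circ T_{(i,k]}^{a^{-1}}$. Finally,
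\begin{equation}\label{eq:reverse}
\check\phi(g) = \int\prod_{i=0}^k f_i\circ T^g_{(i,k]}\,\d\mu,
\end{equation}
which is the correlation function of $f_k,\ldots,f_0$ for the actions $T_k,\ldots,T_1$.
\end{proof}

In particular, $R_\sfn\C_k\subseteq\C_k$ for every mean $\sfn$. Write $\sfm\equiv_k\sfn$ if $\sfm$ and $\sfn$ agree on $\C_k$. For $\phi\in\C_k$, the function $R_\sfn\phi$ depends only on the class of $\sfn$. So $\equiv_k$ is a congruence for the product of means.

Now fix a $k$-system with $k\geq1$, and a tuple $\bff=(f_0,\ldots,f_{k-1})$ of functions bounded by $1$. Put
\[D^g(\bff) := \prod_{i<k}f_i\circ T_{(i,k]}^{g^{-1}},\quad\hbox{so that}\quad\phi(g)=\langle D^g(\bff),f_k\rangle.\]
For a mean $\sfn$, define the \textbf{dual function} $D^\sfn=D^\sfn(\bff)$ by $\langle D^\sfn,f\rangle=\sfn_g\langle D^g,f\rangle$ for $f\in L^2(\mu)$. It is bounded by $1$. Clearly $\sfm\equiv_k\sfn$ if and only if $D^\sfm(\bff)=D^\sfn(\bff)$ for all $k$-systems and all $\bff$. The next lemma is Walsh's reduction.

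\begin{lem}\label{lem:reduce}
For any means $\sfm,\sfn$ and tuples $\bff,\bff'$ on the same $k$-system, the function $h\mapsto\langle D^{h\sfm}(\bff),D^{h\sfn}(\bff')\rangle$ belongs to $\C_{k-1}$.
\end{lem}

\begin{proof}
For $a,h\in G$ we have
\begin{equation}\label{eq:reduce}
D^{ha}(\bff)\circ T^h_{(0,k]} = \prod_{i<k}\big(f_i\circ T_{(i,k]}^{a^{-1}}\big)\circ T^h_{(0,i]}.
\end{equation}
So for fixed $a$ and $b$, the function $h\mapsto\langle D^{ha}(\bff),D^{hb}(\bff')\rangle$ is a correlation function for $T_1,\ldots,T_{k-1}$. Apply $\sfm_a\sfn_b$, and recall that $\C_{k-1}$ is closed and convex.
\end{proof}

To make use of this lemma, we must be able to replace $D^\sfn$ by $D^{h\sfn}$.

\begin{prop}\label{prop:forget}
If $\sfm$ and $\sfn$ are means with $\sfm\sfn=\sfn$, then
\[\sfm_h\|D^{h\sfn}(\bff)-D^\sfn(\bff)\|_2^2=0.\]
\end{prop}

\begin{proof}
Call a uniformly bounded family $(F_h)_{h\in G}$ in $L^\infty(\mu)$ \emph{centred} if $\sfm_h\langle F_h,f\rangle=0$ for all $f\in L^2(\mu)$. Multiplication by a fixed bounded function preserves this property.

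\vspace{7pt}

\emph{Step 1.}\quad We claim that, for every $k\geq0$, every $k$-system, all $f_0,\ldots,f_{k-1}$ and every centred family,
\[I := \sfm_h\sfn_g\int\prod_{i<k}(f_i\circ T^{hg}_{(0,i]})\cdot(F_h\circ T^{hg}_{(0,k]})\,\d\mu=0.\]
We may assume that all functions are bounded by $1$. If $k=0$ then $I=\sfm_h\langle F_h,1\rangle=0$. For $k\geq1$ we argue by induction, using a variant of the van der Corput argument for idempotents in~\cite{BM}.

Fix $r\geq1$, and let $\mathbb{E}$ denote the iterated mean $\sfm_{h_1}\cdots\sfm_{h_r}\sfn_g$. Put $g_j := h_j\cdots h_rg$ and $g_{r+1}:=g$. Since $\sfm\sfn=\sfn$, once $h_1,\ldots,h_j$ are fixed, the remaining means average any function of $g_{j+1}$ according to $\sfn$. For $1\le j\le r$ let
\[v_j := \prod_{1\le i<k}(f_i\circ T^{g_j}_{(0,i]})\cdot(F_{h_j}\circ T^{g_j}_{(0,k]}).\]
As $g_j=h_jg_{j+1}$, we have $\mathbb{E}\langle f_0,v_j\rangle=I$ for each $j$.

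Suppose that $j<l$, and fix $h_1,\ldots,h_{l-1}$. Then $g_j=wg_l$, where $w:=h_j\cdots h_{l-1}$ is fixed. Set
\[f_i' := f_i\cdot(f_i\circ T^w_{(0,i]}),\qquad F_h' := F_h\cdot(F_{h_j}\circ T^w_{(0,k]}).\]
The family $(F'_h)_h$ is centred. Because $T_1^{g_l}$ preserves $\mu$,
\[\langle v_j,v_l\rangle=\int\prod_{1\le i<k}(f_i'\circ T^{g_l}_{(1,i]})\cdot(F'_{h_l}\circ T^{g_l}_{(1,k]})\,\d\mu.\]
Its average over $h_l,\ldots,h_r,g$ vanishes, by the inductive hypothesis for the actions $T_2,\ldots,T_k$. Hence $\mathbb{E}\langle v_j,v_l\rangle=0$. The Cauchy--Schwarz inequality now gives
\[r^2I^2\le\mathbb{E}\|v_1+\cdots+v_r\|_2^2\le r,\]
and $I=0$ because $r$ is arbitrary.

\vspace{7pt}

\emph{Step 2.}\quad The family $F_h := D^{h\sfn}-D^\sfn$ is centred, since $\sfm\sfn=\sfn$. For this family, Step 1 says that $\sfm_h\langle D^{h\sfn},F_h\rangle=0$. Also $\sfm_h\langle D^\sfn,F_h\rangle=0$. Subtracting gives $\sfm_h\|F_h\|_2^2=0$.
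\end{proof}

\subsection{The invariant mean}

Call a mean $\sfn$ \textbf{admissible} if $h\sfn\equiv_k\sfn$ for all $h\in G$ and all $k$. If $\sfn$ is admissible, then so is $\sfn\sfm$ for any mean $\sfm$.

\begin{prop}\label{prop:mean}
Admissible means exist, and they all have the same restriction $\sfM$ to $\bigcup_k\A_k$. The functional $\sfM$ is invariant under left and right translation and under $\phi\mapsto\check\phi$. If $\phi\in\A_k$ and $\s$ is generating, then
\begin{equation}\label{eq:uniform}
\sum_g\s_N(g)\phi(ga)\longrightarrow\sfM(\phi)\quad\hbox{and}\quad\sum_g\s_N(g)\phi(ag)\longrightarrow\sfM(\phi),
\end{equation}
uniformly in $a\in G$.
\end{prop}

\begin{proof}
Let $(a_N)_N$ be any sequence in $G$, and let $\sfn$ be a weak$^\ast$ cluster point of the means $\s_Na_N$. Since $\|\s\s_N-\s_N\|_1\le2/N$, we have $\s\sfn=\sfn$. Proposition~\ref{prop:forget} with $\sfm=\s$ gives $h\sfn\equiv_k\sfn$ for all $h$ in the support of $\s$. The elements $h$ with this property form a subgroup, so $\sfn$ is admissible.

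Next let $\sfm$ and $\sfn$ be admissible. We prove that $\sfm\equiv_k\sfn$ by induction, the case $k=0$ being clear. The function
\[\chi(h) := \langle D^h,D^\sfn\rangle=\langle D^h,D^{h\sfn}\rangle\]
lies in $\C_{k-1}$ by Lemma~\ref{lem:reduce}. Therefore
\[\langle D^\sfm,D^\sfn\rangle=\sfm(\chi)=\sfn(\chi)=\|D^\sfn\|_2^2.\]
By symmetry this also equals $\|D^\sfm\|_2^2$, and so $D^\sfm=D^\sfn$.

This defines $\sfM$ and proves the first limit in~(\ref{eq:uniform}). Since $\sfn a$ is admissible whenever $\sfn$ is, $\sfM$ is right-invariant. Hence $\check\sfn$ is admissible too, which gives $\sfM(\check\phi)=\sfM(\phi)$. The second limit is the first one applied to $\check\phi$ and $\check\s$.
\end{proof}

If $G$ is amenable, then any left-invariant mean is admissible. So $\sfM(\phi)$ is then the limit of the averages of $\phi$ along any left F\o lner sequence, and by inversion along any right one.

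\subsection{Basic functions and norm convergence}

We can now run the argument of~\cite{AusWal}. Fix a $k$-system with $k\geq1$.

\begin{dfn}
A function $b\in L^\infty(\mu)$ is \textbf{basic} if there is a coupling $\lambda$ of $\mu$ with a canonical process on $Y_{k-1}$, invariant under the diagonal action of $G^{k-1}$, such that
\begin{equation}\label{eq:basic}
b\circ T^h_{(0,k]}=\sfE_\lambda\Big(\prod_{i<k}\xi_i\circ S^h_{(0,i]}\,\Big|\,X\Big)\quad\hbox{for all }h\in G.
\end{equation}
\end{dfn}

\begin{prop}\label{prop:basic}
Suppose that $f_1,\ldots,f_{k-1}$ are bounded by $1$, that $f_k\in L^2(\mu)$, and that $\Lambda_N=\Lambda_N(f_1,\ldots,f_k)$ does not tend to $0$ in $\|\cdot\|_2$. Then $\langle b,f_k\rangle\neq0$ for some basic function $b$.
\end{prop}

\begin{proof}
The functions $|\Lambda_N|^2$ are dominated by averages of translates of $|f_k|^2$, so they are uniformly integrable. We may therefore pass to a subsequence along which $\|\Lambda_N\|_1\to\delta>0$. Put $f_{0,N} := \mathrm{sign}\,\Lambda_N$ and $f_{i,N} := f_i$ for $1\le i<k$, and call this tuple $\bff_N$.

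Let $\lambda_N$ be the law of
\[\Big(x,\ \big(f_{i,N}(T_{(i,k]}^{g^{-1}}T^vx)\big)_{i<k,\,v\in G^{k-1}}\Big)\in X\times Y_{k-1},\]
where $x\sim\mu$ and $g\sim\s_N$ are independent. This law is $G^{k-1}$-invariant. Along a further subsequence it converges vaguely to an invariant coupling $\lambda$. Define $b_h\in L^\infty(\mu)$ by requiring that $b_h\circ T^h_{(0,k]}$ equal the right-hand side of~(\ref{eq:basic}). By~(\ref{eq:reduce}), for every $f\in L^2(\mu)$,
\[\beta(h) := \langle b_h,f\rangle=\lim_N\sum_g\s_N(g)\langle D^{hg}(\bff_N),f\rangle.\]
In particular, $\langle b_e,f_k\rangle=\delta$.

If $|f|\le1$, this formula shows that $\beta\in\C_k$, and that $\beta(h)=\sum_a\s(a)\beta(ha)$ for all $h$. Iterating and using~(\ref{eq:uniform}) gives $\beta(h)=\sfM(\beta)$ for all $h$. So $b_h=b_e$ for all $h$, which means that $b_e$ is basic.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
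We use induction on $k$; for $k=0$ the averages are identically $1$. Normalize $f_1,\ldots,f_{k-1}$ to be bounded by $1$. Then $\Lambda_N$ is a contraction of $L^2(\mu)$ in its last argument. If $b$ is basic, then
\[\Lambda_N(f_1,\ldots,f_{k-1},b)=\sfE_\lambda\big(\xi_0\cdot\tilde\Lambda_N(f_1\otimes\xi_1,\ldots,f_{k-1}\otimes\xi_{k-1})\,\big|\,X\big),\]
where $\tilde\Lambda_N$ denotes the averages on the $(k-1)$-system $(X\times Y_{k-1},\lambda)$. These converge by induction. So $\Lambda_N$ converges when $f_k$ lies in the closed span of the basic functions. By Proposition~\ref{prop:basic}, it tends to $0$ when $f_k$ is orthogonal to that span. Finally, the inner product of the limit with any bounded $f_0$ is $\sfM(\phi)$, which does not involve $\s$.
\end{proof}

\section{The decomposition}

Fix a minimal left ideal $L\subseteq\beta G$ and an idempotent $p\in L$. Given $\phi\in\A_k$, we will show that the required decomposition is
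\[\psi := R_p\phi,\qquad\eta := \phi-\psi.\]
Both of these functions lie in $\A_k$.

\subsection{The null part}

\begin{lem}\label{lem:null}
We have $\sfM(\eta^2)=0$. Any $\zeta\in\A_k$ with $\sfM(\zeta^2)=0$ is null, and satisfies $q(\zeta)=0$ for every $q$ in any minimal left ideal.
\end{lem}

\begin{proof}
Let $\sfn$ be admissible. Since $p$ is idempotent, $R_p\eta=0$. Since $p$ is an ultrafilter, it follows that $R_p(\eta^2)=0$. Hence $\sfM(\eta^2)=(\sfn p)(\eta^2)=0$.

The function $\zeta$ is null by~(\ref{eq:uniform}), applied to $\zeta^2$. Suppose that $q(\zeta^2)>\varepsilon>0$. By (L1), finitely many translates of the open set $\{r:r(\zeta^2)>\varepsilon\}$ cover the minimal left ideal containing $q$. So there is a finite $E\subseteq G$ such that $\sum_{a\in E}(agq)(\zeta^2)>\varepsilon$ for all $g\in G$. Applying $\sfn_g$ gives $|E|\,\sfM(\zeta^2)\geq\varepsilon$, a contradiction.
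\end{proof}

We may apply this lemma to both $\eta$ and $\check\eta$. It follows that, for $q$ in any minimal left ideal,
\begin{equation}\label{eq:absorb}
q\equiv_k qp\quad\hbox{and}\quad\check q\equiv_k\check qp.
\end{equation}

\subsection{Construction of a new group}

Let $Z_k := L/\!\equiv_k$, and write $[r]$ for the class of $r$. This is a compact Hausdorff space, whose topology is generated by the functions $\hat\phi([r]) := r(\phi)$ for $\phi\in\C_k$. It is a semigroup with continuous right translations.

\begin{lem}\label{lem:group}
The semigroup $Z_k$ is a group with identity $[p]$, and $\theta(r) := [rp]$ defines a continuous homomorphism from $\beta G$ onto $Z_k$. Every minimal idempotent $q$ satisfies $q\equiv_kp$.
\end{lem}

\begin{proof}
First let $q$ be an idempotent in $L$, and put $\sfm := (p+q)/2$. By (L2) we have $p\sfm=p$ and $q\sfm=q$, so $\sfm\sfm=\sfm$. By Proposition~\ref{prop:forget}, $D^{h\sfm}\to D^\sfm$ in norm both as $h\to p$ and as $h\to q$. Therefore
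\[D^p=D^{p\sfm}=D^\sfm=D^{q\sfm}=D^q,\]
and so $q\equiv_kp$.

By (L3), it follows that $r\equiv_kpr$ for every $r\in L$. Hence $Z_k$ is a homomorphic image of the group $pL$. For $r,s\in\beta G$ we have $sp\in L$, so $\theta(r)\theta(s)=[rpsp]=[rsp]=\theta(rs)$. The map $\theta$ is continuous, and $\theta(r)=[r]$ for $r\in L$. Lastly, if $q$ is any minimal idempotent, then $\theta(q)$ is the identity, and~(\ref{eq:absorb}) gives $q\equiv_kqp\equiv_kp$.
\end{proof}

For $k\geq1$, the natural map $Z_k\to Z_{k-1}$ is a continuous surjective homomorphism. Let $N_k$ be its kernel.

\begin{prop}\label{prop:tower}
The multiplication $N_k\times Z_k\to Z_k$ is jointly continuous, and $N_k$ is a compact topological group.
\end{prop}

\begin{proof}
Fix a $k$-system. Let $V\subseteq L^2(\mu)$ be the closed span of the dual functions $D^z(\bff)$, for all $z\in Z_k$ and all $\bff$. We claim that for $n\in N_k$ the rule
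\[U_nD^z(\bff) := D^{nz}(\bff)\]
defines a linear contraction of $V$.

Take a finite sum $u=\sum_jc_jD^{r_j}(\bff_j)$, choosing representatives $r_j\in pL$, and put $u_h := \sum_jc_jD^{hr_j}(\bff_j)$. Since $pr_j=r_j$, Proposition~\ref{prop:forget} shows that $u_h\to u$ in norm as $h\to p$. Write $n=[s]$, so that $s\equiv_{k-1}p$. The function $h\mapsto\|u_h\|_2^2$ lies in $\A_{k-1}$ by Lemma~\ref{lem:reduce}. Therefore
\[\Big\|\sum_jc_jD^{sr_j}(\bff_j)\Big\|_2^2\le\lim_{h\to s}\|u_h\|_2^2=\lim_{h\to p}\|u_h\|_2^2=\|u\|_2^2,\]
where the inequality holds because the vector on the left is the weak limit of $u_h$ along $s$. This proves the claim.

Now $n\mapsto U_n$ is a representation of a group by contractions, so each $U_n$ is orthogonal. It is weakly continuous, because $n\mapsto nz$ is continuous and $z\mapsto D^z(\bff)$ is weakly continuous. Hence $n\mapsto U_n^\ast$ is strongly continuous. If $P$ is the orthogonal projection onto $V$ and $\phi$ is the correlation function of $(\bff,f_k)$, then
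\[\hat\phi(nz)=\langle D^z(\bff),U_n^\ast Pf_k\rangle,\]
which is jointly continuous in $(n,z)$. As $\phi\in\C_k$ is arbitrary, the first assertion follows. Inversion on the compact space $N_k$ then has closed graph, so it is continuous.
\end{proof}

\begin{prop}\label{prop:central}
The kernel of $Z_k\to Z_1$ centralizes $N_k$. If $G$ is Abelian, then $N_k$ is central in $Z_k$.
\end{prop}

\begin{proof}
For $a\in G$ and $n\in N_k$, put $c_a(n) := \theta(a)n\theta(a)^{-1}$.

\vspace{7pt}

\emph{Step 1.}\quad We show that the automorphisms $c_a$ are equicontinuous. Define $\iota([r]) := \theta(\check r)$ for $r\in L$. By~(\ref{eq:absorb}), we have $\hat\phi(\iota([r]))=r(\check\phi)$ for all $\phi\in\C_k$. So $\iota$ is a well-defined continuous involution of $Z_k$, and $\iota\times\iota$ preserves the set
\[Q := \{(nz,z):\ n\in N_k,\ z\in Z_k\}\]
of pairs with the same image in $Z_{k-1}$. From its definition,
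\begin{equation}\label{eq:iota}
\iota(\theta(a)z)=\iota(z)\theta(a)^{-1}\quad\hbox{for all }a\in G.
\end{equation}

By Proposition~\ref{prop:tower}, $(n,z)\mapsto(nz,z)$ is a homeomorphism onto $Q$. So the sets $Q_W := \{(nz,z):n\in W,\ z\in Z_k\}$, for $W$ a neighbourhood of the identity in $N_k$, form a base of neighbourhoods of the diagonal in $Q$. Each is invariant under simultaneous right translation. By~(\ref{eq:iota}), their images under $\iota\times\iota$ form another such base, invariant under left translation by $\theta(G)$.

Hence for every $W$ there is a $W'$ such that all these left translations map $Q_{W'}$ into $Q_W$. Applying this to the pairs $(n,e)$ with $n\in W'$ gives $c_a(W')\subseteq W$ for all $a\in G$.

\vspace{7pt}

\emph{Step 2.}\quad Fix $n\in N_k$. For $r\in L$, let $n_r := \lim_{a\to r}c_a(n)$. Letting $a\to r$ in the equation $\theta(a)n=c_a(n)\theta(a)$ and using Proposition~\ref{prop:tower}, we obtain
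\[[r]\,n=n_r\,[r].\]
In particular $n_p=n$. If $G$ is Abelian, then $n_r=n$ for all $r$, so $n$ is central.

In general, Step 1 implies that $a\mapsto F(c_a(n))$ is almost periodic for each $F\in C(N_k)$. Almost periodic functions are uniform limits of matrix coefficients of finite-dimensional orthogonal representations. These lie in $\A_1$, being correlation functions of rotations on compact groups. So $n_r=n_p=n$ whenever $r\equiv_1p$.
\end{proof}

\subsection{Completion of the proof}

It remains to identify characteristic $\s$-algebras. Since $\sfM$ is invariant on both sides, the usual van der Corput argument can now be run from either end of~(\ref{eq:corr}).

\begin{lem}\label{lem:char}
If $f_0,\ldots,f_k$ are bounded by $1$, then $\sfM(\phi^2)\le\|\sfE(f_j\,|\,\Sigma_j)\|_2^2$ for each $j$.
\end{lem}

\begin{proof}
This is clear for $k=0$, so let $k\geq1$ and argue by induction. The seminorm $f_j\mapsto\sfM(\phi^2)^{1/2}$ is bounded by $\|f_j\|_2$. It therefore suffices to show that it vanishes when $\sfE(f_j\,|\,\Sigma_j)=0$. The reversal~(\ref{eq:reverse}) preserves $\sfM(\phi^2)$, and identifies $\Sigma_0$ with the $\s$-algebra $\Sigma_k$ of the reversed system. So we may assume that $j\geq1$.

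Then $S:=S_k$ equals $T_{(0,j]}$, and $\Phi:=\Phi_{k-1}$ is the $\s$-algebra $\Sigma_{j-1}$ of the $(k-1)$-system with actions $T_2,\ldots,T_k$. Put $v_g := \prod_{i\geq1}f_i\circ T^g_{(0,i]}$. For $a,b\in G$, the function $g\mapsto\langle v_{ag},v_{bg}\rangle$ is a correlation function of that $(k-1)$-system, with $(f_j\circ S^a)(f_j\circ S^b)$ in position $j-1$.

Let $\tau$ be a finitely supported probability measure on $G$. We have $\phi(g)^2=\langle f_0\otimes f_0,v_g\otimes v_g\rangle$. So the left-invariance of $\sfM$, the Cauchy--Schwarz inequality and the inductive hypothesis give
\begin{align*}
\sfM(\phi^2)^2 &\le\sum_{a,b}\tau(a)\tau(b)\,\sfM_g\big(\langle v_{ag},v_{bg}\rangle^2\big)\\
&\le\sum_{a,b}\tau(a)\tau(b)\,\big\|\sfE\big((f_j\circ S^a)(f_j\circ S^b)\,\big|\,\Phi\big)\big\|_2^2\\
&=\Big\|\sum_a\tau(a)\,(f_j\otimes f_j)\circ(S^a\times S^a)\Big\|^2_{L^2(\mu\otimes_\Phi\mu)}.
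\end{align*}
The element of least norm in the closed convex hull of the orbit of $f_j\otimes f_j$ is its projection onto the invariant functions. This projection is zero by (K2), so the last expression has infimum zero over $\tau$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Let $Z := Z_k$, and let $K_j$ be the kernel of $Z_k\to Z_j$. Then $Z/K_j=Z_j$ and $K_{j-1}/K_j=N_j$. By Lemma~\ref{lem:group} and Propositions~\ref{prop:tower} and~\ref{prop:central}, these data form a $k$-step nil-compactification. Since $\psi(g)=(gp)(\phi)=\hat\phi(\theta(g))$, the function $\psi$ is a $k$-step nilfunction. The function $\eta$ is null by Lemma~\ref{lem:null}.

For uniqueness, suppose that a difference $\zeta$ of two nilfunctions is null. It has the form $\zeta(g)=F(zg)$, with $F$ continuous and $z$ a point in a product of two distal flows. The orbit closure of $z$ is therefore minimal. If $\zeta\neq0$, it follows that there are $\varepsilon>0$ and a finite $E\subseteq G$ such that $\sum_{a\in E}|\zeta(ga)|>\varepsilon$ for all $g$. This is impossible for a null function.

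If $q$ is a minimal idempotent, then $q(\phi)=p(\phi)=\psi(e)$ by Lemma~\ref{lem:group}, which proves (i). Finally, by Lemma~\ref{lem:char}, replacing one $f_j$ by $\sfE(f_j\,|\,\Sigma_j)$ changes $\phi$ by some $\zeta\in\A_k$ with $\sfM(\zeta^2)=0$. Since $gp\in L$ for all $g$, Lemma~\ref{lem:null} gives $R_p\zeta=0$. Doing this for each $j$ in turn proves (ii).
\end{proof}

\begin{rmks}
\emph{1.}\quad Suppose that $G$ is minimally almost periodic, as in~\cite{BRZ}. Then $Z_1$ is trivial. This makes $Z_2=N_2$ a compact topological group containing a dense image of $G$, so it is trivial too, and so on. Thus every correlation function of such a group is a constant plus a null function. If $G$ is also amenable and $f_0=\cdots=f_k=1_A$ with $\mu(A)>0$, then this constant is positive by~\cite[Theorem B]{AusAmen}. In that case the multiple return times of $A$ have density one along every F\o lner sequence.

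\vspace{7pt}

\emph{2.}\quad Theorem~\ref{thm:A} concerns structure only, and we have not addressed lower bounds for $\psi(e)$. Nor have we treated polynomial iterates, for which~\cite{AH} goes further when $G=\mathbb{Z}$. We also make no claim that the groups $Z_k$ can be assembled from Lie groups when $G$ is arbitrary. \fin
\end{rmks}

\end{document}
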